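\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dC}{\mathbb C}\newcommand{\dE}{\mathbb E}\newcommand{\dP}{\mathbb P}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}
\newcommand{\al}{\alpha}\newcommand{\veps}{\varepsilon}\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}\newcommand{\ka}{\kappa}\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf x}\newcommand{\one}{\mathbf 1}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\hY}{\hat Y}
\newcommand{\tp}{\tilde p}\newcommand{\tq}{\tilde q}\newcommand{\tk}{\tilde\kappa}
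\numberwithin{equation}{section}

\title[Local spectrum of heavy-tailed Markov matrices]{Local spectrum of large random Markov chains: Ginibre statistics and delocalization for heavy-tailed weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the random walk on the complete oriented graph with i.i.d.\ weights of tail index $\al\in(0,1)$. Bordenave, Caputo, Chafa\"\i\ and Piras proved that the eigenvalue distribution of its transition matrix has an isotropic limit. We describe the spectrum at the scale of individual eigenvalues, for every $\al$ and everywhere between the origin and the outer edge. In this region the limit has a continuous positive density, which governs the eigenvalue counts down to the optimal scale, and all left and right eigenvectors are completely delocalized. Around every non-real point, the rescaled eigenvalues converge to the Ginibre point process. The proof discloses the weights from the largest to the smallest and follows the resolvent along the resulting jump process.
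\end{abstract}
\maketitle

\section{Introduction}

Let $X_{i,j}$, $1\le i,j\le n$, be i.i.d.\ copies of a positive random variable $\bx$, seen as weights on the complete oriented graph. The associated random walk has transition matrix
\[
M_{i,j}=\frac{X_{i,j}}{\rho_i},\qquad \rho_i=\sum_{j=1}^nX_{i,j}.
\]
Let $\la_1=1,\la_2,\dots,\la_n$ be its eigenvalues and $\mu_M$ their empirical distribution. When $\bx$ has finite variance and a bounded density, the spectrum follows the circular law after rescaling \cite{BCCm}. We are interested in infinite mean, and we adopt the hypotheses of \cite{BCCP}: for some $\al\in(0,1)$,
\begin{enumerate}
\item[(H1)] $s^\al\,\dP(\bx\ge s)$ tends to a limit $c_\bx\in(0,\infty)$ as $s\to\infty$;
\item[(H2)] the law of $\bx$ has a bounded density.
\end{enumerate}
They are in force throughout. By \cite[Th.~1.2]{BCCP}, $\mu_M$ converges weakly, almost surely, to an isotropic law $\mu_\al\neq\delta_0$ on the unit disc. Let $r_\al\in(0,1]$ be the largest modulus of a point in its support. We call \emph{bulk} the set
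\[
\cB_\al=\{z\in\dC:\ 0<|z|<r_\al\}.
\]

A typical row of $M$ puts most of its mass on a bounded number of entries, and it is not clear what to expect below the macroscopic scale. Symmetric matrices with the same tails have delocalized eigenvectors and GOE statistics at small energies \cite{BG17,ALY}, but localized eigenvectors at large energies \cite{BG13,ABL}. For non-Hermitian matrices with independent light-tailed entries, the local circular law, delocalization and Ginibre statistics are established in \cite{BYY}, \cite{RV,AEK} and \cite{TV,MO,Os,DY} respectively. Universality extends to complex sparse matrices with $n^\veps$ entries per row \cite{Os2}, and delocalization to digraphs of logarithmic degree \cite{AT}. For non-Hermitian heavy-tailed matrices, the results of \cite{BCCh,BCCP,HL} concern the macroscopic scale. We show that the oriented chain has no localized phase in its bulk, however small $\al$ is.

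\begin{theorem}[Local law]\label{th:law}
On $\cB_\al$ the measure $\mu_\al$ has a continuous and strictly positive density $f_\al$. For all $z\in\cB_\al$, $\beta\in(0,\frac12)$ and $\varphi\in C_c^\infty(\dC)$, in probability,
\[
n^{2\beta-1}\sum_{k=1}^n\varphi\big(n^\beta(\la_k-z)\big)\longrightarrow f_\al(z)\int\varphi(w)\,d^2w .
\]
\end{theorem}

\begin{theorem}[Eigenvectors]\label{th:deloc}
Let $\cK\subset\cB_\al$ be compact and $\veps>0$. With probability tending to one, every left or right eigenvector $v$ of $M$ with eigenvalue in $\cK$ satisfies $\max_j|v_j|\le n^{-1/2+\veps}|v|$, where $|v|$ is the Euclidean norm.
\end{theorem}

The \emph{Ginibre process} is the determinantal point process on $\dC$ with kernel
\[
\pi^{-1}\exp\big(w\bar w'-\tfrac12|w|^2-\tfrac12|w'|^2\big).
\]
Our main result is the following.

\begin{theorem}[Bulk universality]\label{th:gin}
For every non-real $z\in\cB_\al$, the point process
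\[
\Big\{\sqrt{\pi nf_\al(z)}\,(\la_k-z):\ 1\le k\le n\Big\}
\]
converges in distribution, for the vague topology, to the Ginibre process.
\end{theorem}

The usual route to such results starts from the stability of a self-consistent equation. Here that equation is the distributional recursion of \cite[Sec.~3.4]{BCCP}, for which even uniqueness is left open there. We never solve it. The only information we need on $\mu_\al$ is that it has some mass outside the circle through $z$.

We condition on the values of the weights and disclose their positions, starting with the largest. This turns $M$ into the endpoint of a matrix martingale. When the undisclosed variance per row is $t$, its jumps are polynomially smaller than $\sqrt t$, so the undisclosed weights act as a Brownian noise at every scale. We follow the resolvent along the characteristics of this noise. The last part of the noise is then replaced by a complex Gaussian matrix, and the characteristic polynomial is reduced to that of the spherical ensemble.

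Several ideas are borrowed. Characteristic flows for resolvents come from \cite{SW,HuL}, and from \cite{CES} in the non-Hermitian case. The use of the small entries of a heavy-tailed matrix as a noise is from \cite{ALY}. The comparison of regularized log-determinants follows \cite{TV}, and second moments of determinants are used for tightness as in \cite{BCG}. Besides standard inequalities and the convergence of $\mu_M$, we quote two results.
\begin{enumerate}
\item[(A)] \cite[Th.~4.2]{BCCP} For $a,\delta>0$ there is $b$ such that $\dP(s_{\min}(M-z)\le n^{-b})\le n^{-a}$ for large $n$, if $|z-1|\ge\delta$ and $|z|\le1/\delta$. Here $s_{\min}$ is the least singular value.
\item[(B)] \cite{Kr} If $G,G'$ are independent $k\times k$ standard complex Gaussian matrices, the zeros of $\det(G+wG')$ are determinantal, with kernel $(1+w\bar w')^{k-1}$ with respect to $k\pi^{-1}(1+|w|^2)^{-k-1}d^2w$. Multiplied by $\sqrt k$, they therefore converge to the Ginibre process.
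\end{enumerate}

\begin{remark}[Real axis, origin and edge]
Theorems \ref{th:law} and \ref{th:deloc} include the real points of the bulk. There we expect the statistics of the real Ginibre ensemble, which we do not prove. We prove nothing at the origin or on the circle $|z|=r_\al$, and we do not use the value of $r_\al$.
\end{remark}

Section \ref{se:mart} constructs the martingale. Section \ref{se:init} bounds the resolvent at large scales, and Section \ref{se:flow} propagates these bounds. Theorems \ref{th:law} and \ref{th:deloc} are proved in Section \ref{se:law}, and Theorem \ref{th:gin} in Section \ref{se:gin}.

\subsection*{Conventions}
We fix an annulus $\cK=\{r_-\le|z|\le r_+\}\subset\cB_\al$, and $z$ always belongs to $\cK$. The small constant $\gamma>0$ depends only on $\al$. The exponent $\veps>0$ is fixed, as small as we wish, and the constants $c,C$ do not depend on it. The letter $\La$ denotes a power of $\log n$ which may increase from line to line. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten norms, and $\av g=\frac1n\sum_jg_j$.

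An event holds \emph{w.o.p.} if it fails with probability $O(n^{-a})$ for every $a$. Our resolvent quantities are Lipschitz in the spectral parameters, with polynomial constants. Estimates that hold w.o.p.\ are therefore made uniform by a union bound over a net, which we do without further comment.

\section{Disclosing the weights}\label{se:mart}

\subsection{The martingale}
Divide all weights by $(c_\bx n)^{1/\al}$, which does not change $M$. A generic weight $x$ then satisfies
\begin{equation}\label{eq:tail}
n\dP(x>s)\le Cs^{-\al}\quad(s>0),\qquad n\dP(s<x\le2s)\ge cs^{-\al}\quad(s\ge Cn^{-1/\al}).
\end{equation}
It follows, using also (H2), that $\dP(\rho_1>s)\le Cs^{-\al}$ and $\dE\rho_1^{-2}\le C$, and that w.o.p.\ $\min_i\rho_i\ge1/\La$ and $\av{\rho^{-2}}\le C$. The column sums of $M$ are sums of independent $[0,1]$-valued variables, with mean one. Hence w.o.p.\ they are all at most $\log n$, and their mean square is at most $C$.

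Each row of $X$ consists of $n$ i.i.d.\ weights in uniformly random order. Suppose that all the values are known from the start, and that the position of a weight $x$ is disclosed at time $E/x^2$, where the $E$'s are independent standard exponential variables. Put $T_*=n^{2+\gamma}$ and change the time $T$ into
\[
t=\int_T^\infty\ell(s)\,ds,\qquad
\ell(s)=\begin{cases}n\dE[x^4e^{-sx^2}]&s\le T_*,\\ n(\log n)^5s^{-2}&s>T_*.\end{cases}
\]
\emph{The time $t$ decreases to $0$.} The time $T_*$ becomes $t_*=n^{-1-\gamma}(\log n)^5$, and $t\asymp T^{\al/2-1}+t_*$ for $1\le T\le T_*/2$. Let $\cF_t$ be the available information, and set
\[
X_t=\dE[X\mid\cF_t],\qquad D=\mathrm{diag}(\rho_i),\qquad M_t=D^{-1}X_t,\qquad Y_t(z)=X_t-zD .
\]
A column is \emph{vacant} in row $i$ if no disclosed weight of that row sits there. Let $O_i$ be the set of vacant columns, $m_i=|O_i|$, and $\bar x_i$ the mean of the undisclosed weights of the row. The entries of $X_t$ in $O_i$ equal $\bar x_i$. When a weight $x$ of row $i$ is disclosed, its position $j$ is uniform in $O_i$, and $X_t$ jumps by
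\[
a\,e_i\Big(e_j-\frac{\one_{O_i}}{m_i}\Big)^{\!\top},\qquad a=\frac{m_i}{m_i-1}(x-\bar x_i).
\]

Since $Y_t(z)\one=(1-z)\rho$, we can remove the trivial eigenvalue. Let $\Pi$ and $\Pi_\rho$ be the orthogonal projections on $\one^\perp$ and $\rho^\perp$. Define $\hY_t(z)=\Pi_\rho Y_t(z)\Pi$ and $\hat D=\Pi_\rho D\Pi$, as maps from $\one^\perp$ to $\rho^\perp$. The zeros of $\det\hY_0(z)$ are $\la_2,\dots,\la_n$, and $\hY_t(z)^*u=Y_t(z)^*u$ for $u\perp\rho$. The real vectors $\phi_i=\Pi_\rho e_i$ and $\psi_j=\Pi e_j$ satisfy
\begin{equation}\label{eq:frame}
\sum_{i=1}^n\phi_i\phi_i^*=I,\qquad\sum_{j=1}^n\psi_j\psi_j^*=I .
\end{equation}

More generally, given vectors satisfying \eqref{eq:frame}, consider a pure jump matrix martingale with jumps $a\phi_i\psi^*$, where $a\in\dC$ and $\psi$ is a difference of two convex combinations of the $\psi_j$ and $0$. Let $\nu_i$ be the intensity of $(a,\psi)$ in row $i$ per unit of $t$. Put $\nu=\sum_i\nu_i$ and $C_i=\int|a|^2\psi\psi^*d\nu_i$. We call this noise \emph{admissible} if
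\begin{enumerate}
\item[(N1)] $\int a\psi^*d\nu_i=0$, $\ |a|^2\le(t\vee t_*)^{1+\gamma}$, $\ \int|a|^2d\nu_i\le2$ and $C_i\le\frac2nI$;
\item[(N2)] $\pm(nC_i-I)\le\sum_je_{ij}\psi_j\psi_j^*$, where the array $e_{ij}\in[0,C]$ has row and column sums at most $\delta n$, with $\delta=t^\gamma$ for $t>t_*$ and $\delta=1$ for $t\le t_*$.
\end{enumerate}

\begin{lemma}[Admissibility]\label{le:adm}
W.o.p., the noise of $\hY_t$ is admissible for $t\le n^{-\veps}$, and $M_t\le\bar M:=M+\frac2n\one\one^\top$ entrywise for all $t\le1$.
\end{lemma}

\begin{proof}
W.o.p.\ all the $E$'s are at most $\log^2n$, so the undisclosed weights are at most $T^{-1/2}\log n$. This gives the bound on $a$. For $T\le T_*$, let $L=T^{\al/2}$. By Bernstein's inequality, each row and column contains at most $\La L$ disclosed weights, and $\bar x_i\le\La T^{-1/2}L/n$. Similarly $v_i:=\int a^2d\nu_i=\ell(T)^{-1}\sum x^2a^2$, summed over the undisclosed weights, equals $1+O(\La L^{-1/2}+\La L/n)=1+O(t^{2\gamma})$. We have
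\[
C_i=v_i\Big(\frac1{m_i}\sum_{j\in O_i}\psi_j\psi_j^*-\bar\psi\bar\psi^*\Big),\qquad \bar\psi=\frac1{m_i}\sum_{j\in O_i}\psi_j=-\frac1{m_i}\sum_{j\notin O_i}\psi_j .
\]
So (N2) holds with $e_{ij}=Ct^{2\gamma}+C\one_{j\notin O_i}$. For $T>T_*$ we have $v_i\le m_i/n$, hence $C_i\le I/n$, and we take $e_{ij}=1$. Finally $\bar x_i\le2\rho_i/n$: for $T\le T_*$ because $m_i\ge n/2$, and afterwards because $\bar x_i\le n^{-1-\gamma/3}$.
\end{proof}

We stop the process if these properties fail. Complex Brownian motion with variance $1/n$ per entry is the limit, as $a\to0$, of the admissible noise with jumps $ae^{i\theta}\phi_i\psi_j^*$ at rate $n/a^2$, with $i,j,\theta$ uniform. Our estimates are uniform in $a$, so they apply to it too.

\subsection{Resolvents}
For a possibly rectangular matrix $Y=A-zD$ and $\eta>0$, set
\[
\cG=\eta(Y^*Y+\eta^2)^{-1},\qquad\cH=\eta(YY^*+\eta^2)^{-1},\qquad R=\cG Y^*/\eta,
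\]
and $g_j=\psi_j^*\cG\psi_j$, $h_i=\phi_i^*\cH\phi_i$. For $\hY_t$ the role of $D$ is played by $\hat D$. We will use
\begin{gather*}
YR=I-\eta\cH,\qquad RR^*\le\cG/\eta,\qquad R^*R\le\cH/\eta,\\
x^*\cG x=\sup_v\frac{\eta|x^*v|^2}{|Yv|^2+\eta^2|v|^2},\qquad\partial_\eta\cG=\cG/\eta-2\cG^2 .
\end{gather*}
In particular $\eta\cG$ increases and $\cG/\eta$ decreases with $\eta$. Define
\[
N=\cH^{1/2}D\cG^{1/2},\qquad\chi=\frac1n\|N\|_2^2,\qquad\Phi=\|N\|_4^4,\qquad\xi=\eta\,\partial_\eta\log\av g .
\]
Differentiation gives
\begin{equation}\label{eq:chi}
n\chi=\partial_z\partial_{\bar z}\log\det(Y^*Y+\eta^2),\qquad\frac2n\|R\|_2^2=(1+\xi)\frac{\av g}\eta .
\end{equation}
Let $P(z)$ be the orthogonal projection on the graph $\{(Yv,\eta v)\}$. Its upper left block is $I-\eta\cH$, and
\begin{equation}\label{eq:P}
\|\partial_zP\|=\|N\| .
\end{equation}
Indeed $-N$ is the derivative of the graph, written in the orthonormal frames $\binom Y\eta(Y^*Y+\eta^2)^{-1/2}$ of the graph and $\binom\eta{-Y^*}(YY^*+\eta^2)^{-1/2}$ of its complement.

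The singular values above $C\eta$ contribute at most $2\av g(C\eta)/C$ to $\av g(\eta)$. So if $\av g\asymp1$ on $[\eta,1]$, then
\begin{equation}\label{eq:gap}
\text{at least $cn\eta$ singular values lie below $C\eta$, and }\ \xi(\eta)\le1-c .
\end{equation}

\subsection{Heavy rows}
The matrix $D$ is unbounded, but it is tame on the relevant vectors.

\begin{lemma}[Heavy rows]\label{le:heavy}
The following hold simultaneously for all $t\le1$ and $z\in\cK$.
\begin{enumerate}[1.]
\item With probability $1-o(1)$, for all $u$, $\ |Du|\le n^{2\veps}(|Y_t(z)^*u|+|u|)$. The same is true for the sup norm.
\item Given $\delta_0>0$ there is $K_0$ such that, with probability at least $1-\delta_0-o(1)$, the matrix $\hY_t(z)$ satisfies $\sum_{i:\rho_i>r}\rho_i^2h_i\le K_0nr^{-\al/2}/\eta$ for all $r\ge K_0$ and $\eta\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=\{i:\rho_i>r\}$ and $B=\bar M1_H$, where $1_H$ is the coordinate projection. With $x=Du$ we have $\bar zx=M_t^\top x-Y_t^*u$. Iterating inside $H$ gives, for $i\in H$ and with entrywise moduli,
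\begin{equation}\label{eq:iter}
|x_i|\le\sum_{m\ge0}r_-^{-m-1}\sum_l(B^m)_{li}\big(|(Y_t^*u)_l|+r|u_l|\big),
\end{equation}
provided the spectral radius of $B$ is less than $r_-$.

Given the weights, entries of $\bar M$ in distinct rows are independent with mean $3/n$. Suppose $3s|H|/n\le\beta\le\frac12$. For the matrix $sB$, the simple cycles then have expected total weight at most $2\beta$. The self-avoiding paths ending at a given $i\in H$ have expected total weight at most $1+6s$. A walk is determined by its loop erasure and the ordered list of erased cycles (as in \cite{Wi}). Hence, on an event of probability at least $1-4\beta$, the variables $w_i=\sum_{m,l}s^m(B^m)_{li}$ have conditional mean at most $2+12s$.

For part 1 take $r=n^\veps$ and $s=n^{\al\veps/2}$. Then $\sum_{i\in H}w_i\le n^2$ with probability $1-o(1)$, so the terms $m\ge C/\veps$ in \eqref{eq:iter} are negligible. The other terms are controlled by the row and column sums of $\bar M$, which are at most $\La$.

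For part 2 take $s=12/r_-^2$ and $r$ a large constant. The entries of $B^m$ are at most $3^m$, so $|B^me_i|^2\le(3/s)^mw_i$. Then \eqref{eq:iter} gives $\rho_i^2h_i\le Cr^2w_i/\eta$. Apply Markov's inequality to $\sum_k2^{k\al/2}\sum_{i\in H:\rho_i>2^k}w_i$, whose mean is $O(n)$.
\end{proof}

Splitting $D$ dyadically, part 2 implies, with $p_0=2+\al/4$ and a new $K_0$,
\begin{equation}\label{eq:Sp}
\|\cH^{1/2}\hat D\|_{p_0}\le K_0\,n^{1/p_0}\eta^{-1/2}.
\end{equation}
Put $t_1=n^{-\veps}$. Let $\Omega\in\cF_{t_1}$ be the event that part 1 holds at time $t_1$ and that $\max_i\rho_i\le n^{2/\al}$. Then $\dP(\Omega)\to1$.

\section{Singular values at large scales}\label{se:init}

\begin{proposition}[Initial bounds]\label{pr:init}
There are $C_0,t_0>0$ such that w.o.p., for $n^{-2\veps}\le t\le t_0$ and $t^2\le\eta\le1$, the matrix $\hY_t(z)$ satisfies
\[
C_0^{-1}\le\av g\le C_0,\qquad\av{g^2}\le C_0 .
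\]
For fixed $\beta>0$, the proportion of indices with $g_i+h_i>t^{-\beta}$ is at most $Ce^{-t^{-c}}+n^{-c}$, where $c=c(\beta)$. For $t=t_1$ we have $\max_i(g_i+h_i)\le\La$.
\end{proposition}

We start with a tail estimate. Call a property \emph{robust} if w.o.p.\ it holds for $\hY_t(z)$ and all its perturbations of rank at most $\log^3n$.

\begin{lemma}[Tails]\label{le:tails}
Fix $\theta,a>0$. Let $t,\eta$ be as above, $\eta\le\zeta\le2/\eta$ and $C\le m\le t^{-c}\wedge\log^2n$.
\begin{enumerate}[1.]
\item If robustly $\av{g^{\al/2}}\le2\zeta^{\al/2}$ and at least $\theta n$ of the $h_i$ exceed $\theta/\zeta$, then $\dP(g_j>m^{2/\al}\zeta)\le Ce^{-cm}+n^{-a}$.
\item If robustly at least $\theta n$ of the $g_j$ exceed $\theta\zeta$, then $\dP(h_i>m^{2/\al}/\zeta)\le Ce^{-cm}+n^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=m^{-1/\al}$, and call \emph{marked} the disclosed weights in $(b,2b]$. Row $i$ has a binomial number $c_i$ of them, with mean of order $m$.

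For part 1, let $x_l$ be the marked weights of column $j$ and $i_l$ their rows. Move each $x_l$ to a uniformly chosen vacant column $j_l$ of its row, and call $Y^+$ the resulting matrix. Given $Y^+$, each row in which $j$ is vacant is one of the $i_l$ independently, with probability $c_i/(m_i+c_i)$. Given $\hY_t$, the $j_l$ are independent and nearly uniform. Thus there are constants $c',A$ such that, outside an event of the stated probability:
\begin{itemize}
\item there are at most $Cm$ indices $l$, and at least $3c'm$ of them have $h^+_{i_l}\ge\theta/\zeta$;
\item at most $c'm$ of them have $g_{j_l}>A\zeta$, by Markov's and Chernoff's inequalities;
\item at most $c'm$ of them have $|\phi_{i_l}^*\cH^+\phi_{i_{l'}}|>n^{-1/4}$ for some $l'\neq l$.
\end{itemize}
For the last point, note that the graph of such pairs has degrees at most $n^{1/2}\eta^{-2}$. So the expected number of its forests on $q\le\La$ sampled vertices, without isolated vertex, is at most $(\La n^{-1/2}\eta^{-2})^{q/2}$.

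Suppose $g_j>4A\zeta$ and let $v=\cG\psi_j/g_j$. Then $\psi_j^*v=1$ and $|\psi_{j'}^*v|^2\le g_{j'}/g_j$ for all $j'$. We have $\hY_tv=Y^+v+\beta$ with $\beta=\sum_l(x_l-\bar x_{i_l})(1-\psi_{j_l}^*v)\phi_{i_l}$. Therefore
\[
\frac1{g_j}=\frac{|Y^+v+\beta|^2}\eta+\eta|v|^2\ge\min_{v'}\Big(\frac{|Y^+v'+\beta|^2}\eta+\eta|v'|^2\Big)=\beta^*\cH^+\beta .
\]
At least $c'm$ terms of $\beta$ have a coefficient of modulus at least $b/4$, have $h^+_{i_l}\ge\theta/\zeta$, and are almost $\cH^+$-orthogonal to all other terms. All coefficients are $O(1/\eta)$. Hence $\beta^*\cH^+\beta\ge cmb^2/\zeta-\La\eta^{-2}n^{-1/4}\ge m^{-2/\al}/\zeta$.

For part 2, write $\hY_t=Y^0+\phi_i\beta^*$, where $Y^0$ is obtained by replacing the marked weights of row $i$ by $\bar x_i$. The same variational bound gives $1/h_i\ge\beta^*\cG^0\beta$. Given $Y^0$, the marked positions are a uniform sample from all but $o(n)$ columns, and we conclude in the same way.
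\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:init}]
Let $Y^\circ$ be $Y_t(z)$ with the rows such that $\rho_i>n^{1/100}$ replaced by zero. For this matrix we use the coordinate vectors as $\phi_i,\psi_j$. A perturbation of rank $k$ changes $\sum_jg_j$ term by term by a total of at most $Ck/\eta$, and the same holds for $h$. The rows of $Y^\circ$ are independent, and w.o.p.\ $Y^\circ-\hY_t$ has rank at most $n^{1-c}$. By Azuma's inequality, averages of Lipschitz functions of the $g_j$ or $h_i$ are thus robustly within $n^{-c}\eta^{-C}$ of their expectations for $Y^\circ$. This also gives uniformity in $t$, using a grid with at most $\log n$ jumps between consecutive points.

\emph{Step 1: the radial derivative.} Let $\mathcal L(z,\eta)=\frac1n\dE\log\det(Y^{\circ*}Y^\circ+\eta^2)$, and let $\mathcal A(s,\eta)$ be its average on the circle $|z|=e^s$. It is convex in $s$. Put $\ka_0=2\int\log^+(|w|/r_+)\,d\mu_\al(w)>0$ and consider the inequality
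\begin{equation}\label{eq:LB}
\mathcal A(\log r_+,\eta)\ge2\log r_++2\dE\log\rho_1+\ka_0/2 .
\end{equation}
It holds for $\eta\ge t^{1/4}$, with $3\ka_0/4$ in place of $\ka_0/2$, if $t_0$ is small. Indeed for $Y_0$ it follows from Jensen's formula and the convergence of $\mu_M$. Passing to $Y_t$ costs $C\sqrt t/\eta$, because $\dE\|X-X_t\|_2^2\le Cnt$, and deleting the heavy rows costs $o(1)$.

Hadamard's inequality gives $\mathcal A(s,\eta)\le2s+2\dE\log\rho_1+\ka_0/4$ for a large constant $s$. So \eqref{eq:LB} and convexity imply
\begin{equation}\label{eq:slope}
\partial_s\mathcal A(s,\eta)\le2-c\qquad\text{for all }s\le\log r_+ .
\end{equation}

\emph{Step 2: removing a row.} Assume \eqref{eq:LB}. Let $\mathbf r=\mathbf v-z\rho_1e_1^\top$ be the first row of $Y^\circ$, with $\mathbf v=0$ and $\rho_1=0$ if it was deleted. Let $\cG^\circ$ be the matrix $\cG$ computed without this row, and $\Sigma=\mathbf v\cG^\circ\mathbf v^\top$. Then
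\[
h_1=(\eta+\mathbf r\cG^\circ\mathbf r^*)^{-1},\qquad Re_1=h_1\cG^\circ\mathbf r^*,\qquad z\partial_z\mathcal L=-\dE[z\rho_1R_{11}].
\]
The vector $\mathbf v$ is exchangeable and independent of $\cG^\circ$. So $\dE|\rho_1\mathbf v\cG^\circ e_1|\le Cn^{1/50-1/2}/\eta$, and the off-diagonal part of $\Sigma$ obeys the same bound. It follows that $h_1(\eta+\Sigma)\le1+o(1)$ with an error small in $L^1$, and that
\[
z\partial_z\mathcal L=1-\dE[h_1(\eta+\Sigma)]+O(n^{-2/5}).
\]
The main term is real. Hence the angular derivative of $\mathcal L$ is $O(n^{-2/5})$, and $\mathcal L=\mathcal A+O(n^{-2/5})$. The second derivatives are $O(n^{1/50}\eta^{-2})$, so the radial derivatives of $\mathcal L$ and $\mathcal A$ differ by $o(1)$. By \eqref{eq:slope}, $\dP(h_1(\eta+\Sigma)\ge c)\ge c$.

\emph{Step 3: fixing the scale.} Let $\zeta=(\dE\av{(g+\eta)^{\al/2}})^{2/\al}$. The diagonal part of $\Sigma$ is at most $2\sum_jX_{1,j}^2\cG^\circ_{jj}+o(\eta)$. By \eqref{eq:tail}, $n\dE[1\wedge sx^2]\le Cs^{\al/2}$, whence $\dP(\Sigma>A\zeta)\le CA^{-\al/2}+o(1)$. Thus $\dP(h_1\ge c/\zeta)\ge c$.

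Part 1 of Lemma \ref{le:tails}, with the trivial bound $g_j\le1/\eta$, now gives $\dE\av{g^2}\le C\zeta^2$. If $\zeta\le C\eta$, the identity $\av g=\av h$ forces $\eta\ge c$, and then $\zeta\asymp1$. Otherwise the Paley--Zygmund inequality gives $\dP(g_1\ge c\zeta)\ge c$, and part 2 gives $\dE\av h\le C/\zeta$. Then $\zeta\asymp\dE\av g=\dE\av h\asymp1/\zeta$, so again $\zeta\asymp1$. All assertions of the proposition follow for this $\eta$, from Lemma \ref{le:tails} and concentration.

In particular $\partial_\eta\mathcal A(\log r_+,\eta)\le C$ as long as \eqref{eq:LB} holds, since $\partial_\eta\mathcal L=2\dE\av g$. By continuity, \eqref{eq:LB} extends from $\eta=t^{1/4}$ down to $\eta=t^2$.
\end{proof}

\section{The characteristic flow}\label{se:flow}

In this section $Y=A_t-zD$ is an $n_1\times n_2$ matrix driven by an admissible noise from a time $t_+\le n^{-\veps}$. A \emph{characteristic} is a solution of $d\eta/dt=\av g$, so that $\eta$ decreases with $t$. We stop it when it reaches
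\[
\eta_-(t)=\max\big\{n^{\veps-1}(1+|n_1-n_2|),\ (t\vee t_*)^{1+\gamma/2}\big\}.
\]
We assume $\eta_-(t_+)=o(t_+)$. The letter $\om$ denotes $n^{-c\veps}$, with $c$ decreasing from line to line. A subscript $+$ marks initial values.

\begin{proposition}[Conservation along characteristics]\label{pr:flow}
Suppose that at time $t_+$, for $t_+/(4C_1)\le\eta\le1$, we have $C_1^{-1}\le\av g\le C_1$ and $g_j,h_i\le\La$. Then w.o.p.\ every $(t,\eta)$ with $t\le t_+/4$ and $\eta_-(t)\le\eta\le\frac12$ is reached by a characteristic started in that range. Along it:
\begin{enumerate}[1.]
\item For any given family of polynomially many vectors $x$, the forms $x^*\cG x$ and $x^*\cH x$ are constant up to a factor $1+O(\om)$. In particular so are $g_j$, $h_i$ and $\av g$.
\item $|\xi|\le C(\eta/t_++\om)^{1/2}$ at times $t\le t_+/2$.
\item $\chi\asymp\chi_+$, and $\chi$ is constant up to a factor $1+O(\om)$ on the part where $\eta\le n^{-\veps/2}t_+$.
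\item $\eta\Phi\le C\eta_+\Phi_++\La n\chi_+^2$.
\end{enumerate}
\end{proposition}

\subsection{One jump}
We stop a characteristic also if $\av g$ or one of the $g_j,h_i$ leaves its initial range by a factor $2$. Consider a jump $a\phi\psi^*$, with the phase of $a$ absorbed in $\phi$. Put $b=a/\sqrt\eta$, $g=\psi^*\cG\psi$, $h=\phi^*\cH\phi$, $r=\psi^*R\phi$, and
\[
p=\eta^{-1/2}\cG^{1/2}Y^*\phi,\qquad q=\cG^{1/2}\psi,\qquad\tp=\eta^{-1/2}\cH^{1/2}Y\psi,\qquad\tq=\cH^{1/2}\phi .
\]
Then $b\le\om$, $\ |p|,|\tp|\le2$, $\ |q|,|\tq|\le\La$, and $ar=b\,q^*p=O(\om)$. The vectors $p,\tq$ depend on the row, and $q,\tp$ on the column.

Apply Woodbury's formula to the resolvent $\big(\begin{smallmatrix}i\cH&R^*\\R&i\cG\end{smallmatrix}\big)$ of $\big(\begin{smallmatrix}0&Y\\Y^*&0\end{smallmatrix}\big)$. It shows that $\det(Y^*Y+\eta^2)$ is multiplied by
\[
\Delta=|1+ar|^2+a^2gh,
\]
and that $\cG$ becomes $\cG^{1/2}(I+\ka)\cG^{1/2}$, where $\ka=\ka'+\ka''$ and
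\begin{equation}\label{eq:kappa}
\ka'=-\frac b\Delta\big((1+a\bar r)pq^*+(1+ar)qp^*\big),\qquad\ka''=\frac{b^2}\Delta\big(g\,pp^*-\eta h\,qq^*\big).
\end{equation}
Likewise $\cH$ becomes $\cH^{1/2}(I+\tk)\cH^{1/2}$, with $(\tp,\tq,h,g,\bar r)$ in place of $(p,q,g,h,r)$. We have $\Delta=1+O(\om)$ and $\|\ka\|,\|\tk\|\le\om$.

Two rules bound all our integrals. First, summing over the vectors \eqref{eq:frame} gives $\sum_ip_ip_i^*=I-\eta\cG$ and $\sum_jq_jq_j^*=\cG\le I/\eta$, so that by (N1)
\begin{equation}\label{eq:rule}
\int b^2pp^*\,d\nu\le\frac2\eta I,\qquad\int b^2\eta\,qq^*\,d\nu\le\frac2\eta I,
\end{equation}
and the same holds with tildes. Second, since $C_i\le\frac2nI$, the $\nu_i$-integral of $a^2$ times a nonnegative quadratic form in $\psi$ is at most $\frac2n$ times the sum of this form over the $\psi_j$. For instance
\begin{equation}\label{eq:mixed}
\int a^2|r|^2d\nu_i\le\frac{2h_i}{n\eta},\quad\int a^2|\tp^*Bp|^2d\nu\le\frac2n\|B\|_2^2,\quad\int a^2|\tq^*Bq|^2d\nu\le\frac{2\|B\|_2^2}{n\eta^2}.
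\end{equation}

We measure time by $\tau=-\log\eta$, so $d\tau=\av g|dt|/\eta$ and the total length is $O(\log n)$. We write
\[
dF=\mathcal D\,d\tau+O_*(\cS)
\]
if the jumps of $F$ are $O(\om\cS)$ and, per unit of $\tau$, its drift is $\mathcal D+O(\om\cS)$ and its variance is $O(\om\cS^2)$. By Freedman's martingale inequality, w.o.p.\ the integral of $(dF-\mathcal D\,d\tau)/\cS$ then remains $O(\om)$. For $t\le t_*$ the drift errors below have $\La$ in place of $\om$. This period has $\tau$-length at most $n^{-\gamma/2}$, so it is harmless.

\begin{lemma}[Drift and variance]\label{le:step}
For fixed $x,B_1,B_2$, and $N_k=\cH^{1/2}B_k\cG^{1/2}$, along a characteristic,
\begin{align}
d(x^*\cG x)&=O_*(x^*\cG x),\qquad d(x^*\cH x)=O_*(x^*\cH x),\label{eq:lin}\\
d\tr(\cH B_1\cG B_2^*)&=\frac2n\tr(\cH B_1R)\,\overline{\tr(\cH B_2R)}\,|dt|+O_*(\|N_1\|_2\|N_2\|_2).\label{eq:bil}
\end{align}
Moreover, for any matrices $N_1,N_2$, and also with $\ka'$ in place of $\ka$,
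\begin{equation}\label{eq:var}
\int\|N_1\ka N_2^*\|_1^2\,d\nu\le\frac C{n\eta^2}\|N_1\|_2^2\|N_2\|_2^2+\frac\om\eta\|N_1\|_4^2\|N_2\|_4^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first term in \eqref{eq:var} comes from $\ka'$, by the second rule. The other comes from $\ka''$, by \eqref{eq:rule} and $|N_1p|^2\le2|N_1^*N_1p|$.

The term $bpq^*$ is centered. Its coefficient in $\ka'$ differs from $-1$ by $O(a|r|+a^2\La)$. By Cauchy--Schwarz, \eqref{eq:rule} and \eqref{eq:mixed}, we get $\|\int\ka'd\nu\|\le\La((n\eta)^{-1/2}+\max a)/\eta$. By (N2), $\tr(C_i\cG)=\av g+O(\delta\La)$ and $\sum_ih_iC_i=\av hI+O(\delta\La)$. Also $|\av g-\av h|=|n_1-n_2|/(n\eta)\le\om$. Hence, in operator norm,
\[
\int\ka\,d\nu=\frac{\av g}\eta(I-\eta\cG)-\av h\cG+O\Big(\frac\om\eta\Big)=\av g\,\cG^{-1/2}(\partial_\eta\cG)\cG^{-1/2}+O\Big(\frac\om\eta\Big).
\]
The main term is cancelled by the motion of $\eta$. With \eqref{eq:var}, this shows that any linear increment $\tr(S\ka)$, together with the effect of that motion, is $O_*(\|S\|_1)$. The same holds for $\tk$, and \eqref{eq:lin} follows.

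In \eqref{eq:bil} there remains the cross term $\tr(\tk N_1\ka N_2^*)$, whose variance is negligible by \eqref{eq:var}. Its parts involving $\ka''$ or $\tk''$ have negligible drift, by \eqref{eq:rule} and $\|\ka\|,\|\tk\|\le\om$. The product of $\tk'$ and $\ka'$ has four terms. Two of them pair $p$ with $\tp$ and $q$ with $\tq$, and are smaller than the scale by a factor $1/(n\eta)$, by \eqref{eq:mixed}. The other two are
\[
b^2(\tq^*N_1p)\overline{(\tp^*N_2q)}\quad\text{and}\quad b^2(\tp^*N_1q)\overline{(\tq^*N_2p)},
\]
up to factors $1+O(\om)$. Their absolute integrals are at most $\La\|N_1\|_2\|N_2\|_2/\eta$. Replacing $C_i$ by $I/n$ costs $\sqrt\delta$ times this bound, by (N2) and Cauchy--Schwarz. Finally $\sum_i\tq_i^*N_kp_i=\sum_j\tp_j^*N_kq_j=\sqrt\eta\tr(\cH B_kR)$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:flow}}
Since $|\partial_\eta\av g|\le\av g/\eta$, characteristics depend on their initial value in a Lipschitz way, with a polynomial constant. So it suffices to treat a net of them.

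\emph{Part 1} follows from \eqref{eq:lin}. It shows that the additional stopping never occurs. The characteristics are ordered and descend at speed at least $c$, whereas $\eta_-(t)$ moves at speed $o(1)$. The lowest one is stopped before time $t_+/2$, and the highest stays above $\frac12$. So they cover the stated region.

\emph{Part 2.} We may assume $\eta\le ct_+$. By part 1, the characteristic through $(t,\eta)$ starts at a point $\eta_+\asymp t_+$ such that
\[
(t_+-t)\av g_+(\eta_+)/\eta_+=1+O(\eta/t_++\om).
\]
By \eqref{eq:gap}, the logarithmic derivative of the left side in $\eta_+$ is at most $-c$. So $\av g$ at time $t$ varies by $O(\eta/t_++\om)$ on $[\eta,2\eta]$. Interpolate with $|\partial_\eta^2\av g|\le C/\eta^2$.

\emph{Part 3.} Let $y=n^{-1}\sqrt\eta\tr(\cH DR)$, so that $|y|^2\le\chi\av g$. We claim that
\begin{equation}\label{eq:sys}
d\chi=\frac{2|y|^2}{\av g}\,d\tau+O_*(\chi),\qquad dy=\big(\xi-\tfrac12\big)y\,d\tau+O_*(\sqrt\chi).
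\end{equation}
The first equation is \eqref{eq:bil}. For the second, consider $F=n\sqrt\eta\,y=\tr(\cH D\cG Y^*)$, with the scale $\cS=\|N\|_2\sqrt{n\eta}$. We apply \eqref{eq:bil} with $B_2$ frozen at the current value of $Y$. Since $\tr(\cH YR)=\eta\|R\|_2^2$, \eqref{eq:chi} gives a drift $(1+\xi)F\,d\tau$. The jump of $Y^*$ itself adds $a\phi^*\cH_{\rm new}D\cG_{\rm new}\psi$, which by \eqref{eq:kappa} equals
\[
a\Delta^{-2}\big((1+a\bar r)\tq-bh\tp\big)^*N\big((1+ar)q-bgp\big).
\]
The term $a\,\tq^*Nq$ is centered. Its correction has coefficient $O(a^2|r|+a^3\La)$ and is negligible by \eqref{eq:mixed}. The two terms with coefficient $ab$ have drift $-(\av g+\av h)\tr(\cH DR)|dt|$, that is $-2F\,d\tau$, up to $O(\om\cS)d\tau$. The last term is negligible by \eqref{eq:rule}, and so are the variances. Thus $dF=(\xi-1)F\,d\tau+O_*(\cS)$, which proves \eqref{eq:sys}.

A characteristic that survives until time $t_+/4$ spends only a bounded $\tau$-time in the region $\eta\ge t_+/C$. There $\chi$ changes by a bounded factor. Afterwards $|\xi|\le\frac14$ by part 2, so \eqref{eq:sys} gives $|y|\le C\sqrt{\chi_+}((\eta/t_+)^{1/4}+\om)$ as long as $\chi\le\chi_+\log n$. Inserting this in the first equation proves part 3.

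\emph{Part 4.} Put $S=N^*N$, $E=N^*\tk N$ and $\Phi_0=n\chi^2/\eta$. After a jump, $\Phi$ becomes $\tr((I+\ka)(S+E))^2$. The terms linear in $\ka$ or $\tk$ are $O_*(\Phi)$, as in Lemma \ref{le:step}. Since $0\le S+E\le2S$, the remainder is at most
\[
C\big(\|N\ka N^*\|_2^2+\|E\|_2^2+|\tr(\ka SE)|\big).
\]
By \eqref{eq:var}, the first two terms integrate to at most $(C\Phi_0+\om\Phi)/\eta$. In the third, the part with $\ka''$ is at most $\|S\ka''\|_2^2+\|E\|_2^2$, and $\int\|S\ka''\|_2^2d\nu\le\om\Phi/\eta$. The part with $\tk''$ is symmetric.

What remains is $b^2$ times four products. Two are bounded by $|\tp^*NSp||\tq^*Nq|$ and $|\tq^*NSq||\tp^*Np|$, to which we apply \eqref{eq:mixed} and $\|NS\|_2\le\sqrt\Phi\|N\|_2$. The other two are bounded by $\La|Sp||N^*\tq||N^*\tp|$ and $\La|NN^*\tp||Nq||Np|$, to which we apply Cauchy--Schwarz and the two rules. Each contributes at most $\La\sqrt{\Phi\Phi_0}/\eta$.

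Hence, for a large enough $\La$, the logarithm of $\Phi+\La n\chi_+^2/\eta$ has drift at most $(1+1/\log n)\,d\tau$, up to $O_*(1)$. This proves part 4. \qed

\section{Local law and delocalization}\label{se:law}

For $t\le n^{\gamma/4-1}$ define
\[
Z_t(z)=\hY_t(z)+\sqrt{t/n}\,G,
\]
where $G$ is an independent standard complex Gaussian matrix. Thus $Z_0=\hY_0$, and $Z_t$ is obtained by running the disclosure until time $t$ and a Brownian noise afterwards. On $\Omega$ we have $\|N\|\le n^{C\veps}$ at time $t_1$ for $t_1^2\le\eta\le1$. Put $\eta_0=n^{\veps-1}$. Propositions \ref{pr:init} and \ref{pr:flow} give, w.o.p.\ on $\Omega$, for both $\hY_t$ and $Z_t$ and for $\eta_0\le\eta\le1$,
\begin{equation}\label{eq:apriori}
\av g\asymp1,\qquad g_j,h_i\le\La,\qquad\chi\le n^{C\veps},\qquad\eta\Phi\le n^{1+C\veps}.
\end{equation}

\subsection{Proof of Theorem \ref{th:deloc}}
Let $Mv=\la v$ with $\la\in\cK$. Then $\hY_0(\la)\Pi v=0$, so $|(\Pi v)_j|^2\le\eta_0g_j|v|^2$. The entries of $v-\Pi v$ are at most $|v|/\sqrt n$. A left eigenvector has the form $Du$ with $Y_0(\la)^*u=0$, and then $u\perp\rho$. Thus $|u_i|^2\le\eta_0h_i|u|^2$. We conclude by Lemma \ref{le:heavy} for the sup norm and $|Du|\ge|u|/\La$, since $\veps$ is arbitrary. \qed

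\subsection{Proof of Theorem \ref{th:law}}
Let $Z=Z_t$, with $t=0$ or $1/n\le t\le n^{\gamma/4-1}$. For fixed $z$ and $a$ we have $s_{\min}(Z)\ge n^{-b}$ with probability $1-O(n^{-a})$. This follows from (A) if $t=0$, and from the Gaussian component otherwise. Then, by \eqref{eq:apriori},
\begin{equation}\label{eq:reg}
0\le\log\det(Z^*Z+\eta_0^2)-\log|\det Z|^2\le Cn^\veps\log n .
\end{equation}
The function $\log|\det Z(z)|$ has a polynomially bounded $L^2$ norm on any disc of polynomial size, so the exceptional $z$ are negligible in integrals. Let $\varphi_n$ be a dilate of a fixed test function, supported in $\cK$. Green's formula and \eqref{eq:chi} give, in probability,
\begin{equation}\label{eq:girko}
\sum_{\la:\ \det Z(\la)=0}\varphi_n(\la)=\frac n\pi\int\varphi_n(z)\chi(z,\eta_0)\,d^2z+O(n^{2\veps}).
\end{equation}
The theorem is thus a consequence of the next proposition.

\begin{proposition}[The density]\label{pr:dens}
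The measure $\mu_\al$ has a continuous positive density $f_\al$ on $\cB_\al$. For $Z$ as above, $\chi(z,\eta_0)\to\pi f_\al(z)$ in probability, locally uniformly in the interior of $\cK$.
\end{proposition}

To prove it we extend the flow up to a time of order one, where a small proportion of the rows and columns misbehave. Let $t_2=n^{-2\veps}$, and consider the cone $t_2\le t\le t_0$, $t/C\le\eta\le Ct$. By Proposition \ref{pr:init}, it is invariant under the backward flow of characteristics.

\begin{lemma}[Macroscopic part of the flow]\label{le:macro}
Work on the event of part 2 of Lemma \ref{le:heavy}, and take $t_0$ small in terms of $K_0$. W.o.p., in the cone, the equations $d\av g=O_*(1)$ and \eqref{eq:sys} hold in the following sense. The drift errors are as before with $\om=t^c$, plus a term $O(t^{10})\,d\tau$. The martingale parts remain $O(n^{-c})$.
\end{lemma}

\begin{proof}
Fix a small $\beta$. Call column $j$ exceptional if $g_j>t^{-\beta}$ at $\eta=t$. Call row $i$ exceptional if $h_i>t^{-\beta}$ at $\eta=t$, or $|v_i-1|>t^{2\gamma}$, or it has an undisclosed weight with $4x^2>t^{1+\gamma}$. By Proposition \ref{pr:init} and Bernstein's inequality, w.o.p.\ their proportion is at most $\pi_t=Ce^{-t^{-c}}+n^{-c}$.

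For a jump in a non-exceptional row and column, the expansions of Section \ref{se:flow} are valid with $\La=t^{-C\beta}$. Their remainders therefore have relative size $t^c$. The non-exceptional rows satisfy (N1) and (N2).

For an arbitrary jump, $\Delta^{\pm1}\le((1+a)/t)^C$, since $\Delta^{-1}$ is the factor of the reverse jump. So the increments of $n\av g$, $n\chi$ and $ny$, and all terms of their expansions, are at most
\[
(1+a)^Ct^{-C}\big(1+|Np|^2+|Nq|^2+|N^*\tp|^2+|N^*\tq|^2\big).
\]
By \eqref{eq:Sp} and Jensen's inequality, the last factor has a moment of order $p_0/2>1$, over rows and columns, which is at most $t^{-C}$. W.o.p.\ any fixed empirical moment of the rates $\int(1+a)^Cd\nu_i$ is at most $t^{-C}$.

Now replace the increments in exceptional columns by their expansions, and the contributions of exceptional rows by their main terms with $C_i=I/n$. This restores the cancellations of Section \ref{se:flow}. By H\"older's inequality it changes the drifts of $\av g,\chi,y$ by at most $t^{-C}\pi_t^c\le t^{10}$, for small $t_0$ and $\veps$.

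Finally $\|N\|^2\le n^{1-c}$ by \eqref{eq:Sp}. So the jumps of $\av g,\chi,y$ are $O(n^{-c})$, and their total variance is $O(n^{C\veps-c})$. Apply Freedman's inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dens}]
Follow the characteristic that ends at $(0,\eta_0)$. By Proposition \ref{pr:flow} it lies in the cone at time $t_2$, where $\eta=t_2\av g(1+o(1))$ and $\chi=\chi(z,\eta_0)(1+o(1))$.

At time $t_0$ we have $ct_0^2\le\chi\le K_0^2Ct_0^{-2}$. The upper bound is \eqref{eq:Sp}. For the lower bound, note that nine tenths of the rows have $c\le\rho_i\le C$. Thus $\cG,\cH\ge c\eta$ on spectral subspaces of codimension at most $n/5$, while $\hat D$ has at least $4n/5$ singular values above $c$.

We now repeat the proofs of parts 2 and 3 of Proposition \ref{pr:flow}, using Lemma \ref{le:macro}. First, $\av g$ is constant up to $O(t^c)+o(1)$ on $[t_2,t]$, and $|\xi|\le\frac14$ for $t\le t_0/C$. Next, $\chi$ stays comparable to its value at time $t_0$, and $|y|\le C(t_0)t^c+o(1)$. So $\chi$ varies by at most $C(t_0)t^c+o(1)$ on $[t_2,t]$.

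Let $\eta_t(z)$ be the root of $\eta=t\av g$ at time $t$. By \eqref{eq:gap} it is stable, so our characteristic passes at time $t$ through $\eta_t(z)(1+O(t^c)+o(1))$. Writing $\chi_t$ for the value at time $t$, we obtain
\[
\sup_{z}|\chi(z,\eta_0)-\chi_t(z,\eta_t(z))|\le C(t_0)t^c+o(1).
\]
For fixed $t$, the function $\chi_t(z,\eta_t(z))$ has a modulus of continuity independent of $n$. Indeed $\partial_z\cG=R\hat D\cG$ and $\partial_z\cH=\cH\hat DR$ are bounded in the norm $n^{-1/2}\|\cdot\|_2$ by \eqref{eq:Sp}. By Lemma \ref{le:heavy}, $D$ may be truncated in $\chi_t$ with a uniformly small error.

Hence, with probability arbitrarily close to one, the functions $\chi(\cdot,\eta_0)$ are asymptotically equicontinuous and bounded above and below by positive constants. By \eqref{eq:girko} with $t=0$ and a fixed test function, they converge weakly to $\pi\mu_\al$. So $\mu_\al$ has a continuous positive density and the convergence is uniform. The case $t>0$ follows, since $\chi_{t_2}$ is the same for all the $Z_t$.
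\end{proof}

\section{Ginibre statistics}\label{se:gin}

Fix a non-real $z_0$ in the interior of $\cK$, and write $z=z_0+w/\sqrt n$. Let $k=\lfloor n^{\vartheta}\rfloor$ and $K=k^{100}$, where $\vartheta$ is small in terms of $\al$, $\cK$ and $z_0$, and $\veps$ is small in terms of $\vartheta$. The letter $B$ denotes $n^{C\veps}$. All statements are on the event $\Omega$. Theorem \ref{th:gin} follows from two propositions.

\begin{proposition}[Gaussian component]\label{pr:gauss}
The zeros of $w\mapsto\det Z_{K/n}(z)$, multiplied by $\sqrt{\pi f_\al(z_0)}$, converge to the Ginibre process. Moreover $s_{\min}(Z_{K/n}(z_0))\ge k^{-2}/n$ with probability $1-O(1/k)$, uniformly in $z_0$.
\end{proposition}

\begin{proposition}[Comparison]\label{pr:comp}
Let $\sigma$ be a signed measure of bounded total variation on $\{|w|\le C\}\times[k^{-6}/n,1/n]$, and put $\mathcal J(Z)=\int\log\det(Z(z)^*Z(z)+\eta^2)\,\sigma(dw,d\eta)$. If $f$ is bounded with three bounded derivatives, then
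\[
\big|\dE[f(\mathcal J(Z_0))-f(\mathcal J(Z_{K/n}));\Omega]\big|\le1/k .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:gin}]
By \eqref{eq:apriori} at $\eta_0$, the singular values of both matrices satisfy $\sum_as_a^{-2}\le Cn^\veps(n^2+s_{\min}^{-2})$. Consider
\[
\mathcal J=\sum_a\log\frac{s_a^2+4\eta^2}{s_a^2+\eta^2},\qquad\eta=k^{-4}/n .
\]
For $Z_{K/n}$ it is at most $k^{-3}$ with probability $1-O(1/k)$. It is at least $\log\frac52$ whenever $s_{\min}\le\eta$. By Proposition \ref{pr:comp}, $s_{\min}(Z_0(z))\ge k^{-4}/n$ with probability $1-O(1/k)$, for each bounded $w$.

So, for both matrices, replacing $\log|\det Z|^2$ by $\log\det(Z^*Z+k^{-12}n^{-2})$ costs at most $k^{-3}$ with probability $1-O(1/k)$. In the remaining cases we use \eqref{eq:reg}. The error thus tends to zero in $L^1(d^2w)$ on compact sets, in probability. By Green's formula, each smooth linear statistic of the zeros is a functional $\mathcal J$ up to $o(1)$. The two propositions give the result.
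\end{proof}

\subsection{Gaussian determinants}

\begin{lemma}[Reduction to the spherical ensemble]\label{le:sph}
Let $G_0$ and $G_1$ be independent standard complex Gaussian matrices with $k$ rows, $G_0$ being square. Let $F(w)$ and $S(w)$ be deterministic holomorphic matrices with $k$ columns, on discs exhausting $\dC$. Suppose that, locally uniformly as $k\to\infty$,
\[
\|F(w)-wF_1\|_2\to0,\qquad\|F_1\|_2\to1,\qquad\|F_1\|\to0,\qquad\|S(w)\|\le k^{-3}.
\]
Then the zeros of $\det(G_0+G_1F(w)+S(w))$ converge to the Ginibre process.
\end{lemma}

\begin{proof}
Suppose first $S=0$. Let $\Sigma$ be the diagonal matrix of the singular values $s_1\le\dots\le s_k$ of $G_0$. Divided by $\det G_0$, our function has the law of
\[
\det(I+GJ(w)),\qquad J(w)=F(w)\mathcal V\Sigma^{-1},
\]
where $G$ is Gaussian, $\mathcal V$ is Haar unitary, and $G,\mathcal V,\Sigma$ are independent.

Deleting $d$ columns of $G_0$ and using the mean of an inverse Wishart matrix gives $\dE\sum_{a>d}s_a^{-2}\le k/d$. By Markov's inequality along dyadic $d$, with probability arbitrarily close to one we have $ks_a^2\ge a^{3/2}/C$ for all $a$. We condition on such a $\Sigma$.

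Let $e_m$ be the sum of the principal minors of order $m$. Distinct minors of $G$ are orthogonal. So the Cauchy--Binet formula gives $\dE_G|e_m(GJ)|^2=m!\,e_m(J^*J)$, and shows that $e_m(GJ)$ is continuous in $L^2$ as a function of $J$ for $\|\cdot\|_2$, uniformly on bounded sets. Averaging over $\mathcal V$,
\[
\dE|e_m(GJ)|^2=m!\,\frac{e_m(F^*F)\,e_m(\Sigma^{-2})}{\binom km}\le\|F\|_2^{2m}m^me_m(\Sigma^{-2}/k)\le\frac{(C\|F\|_2)^{2m}}{m^{m/2}}.
\]
Hence the functions $\det(I+GJ(w))$ are tight, and their expansions in $m$ converge uniformly in $k$.

Let $J_1=F_1\mathcal V\Sigma^{-1}$. Then $\dE\|J(w)-wJ_1\|_2^2\to0$, so $J(w)$ may be replaced by $wJ_1$. This does not change in law if $J_1$ is replaced by $|J_1|=(J_1^*J_1)^{1/2}$. Each fixed corner of $k\mathcal V^*F_1^*F_1\mathcal V$ tends to the identity, because $\|F_1\|_2\to1$ and $\|F_1\|_4\to0$. The trace of $J_1^*J_1$ outside a large corner is small. Thus $\|J_1^*J_1-\Sigma^{-2}/k\|_1\to0$ in probability. By the Powers--St\o rmer inequality, $\||J_1|-\Sigma^{-1}/\sqrt k\|_2\to0$.

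Our function therefore has the same subsequential limits as $\det(G_0+wG'/\sqrt k)/\det G_0$, with $G'$ an independent copy of $G_0$. These limits equal $1$ at the origin. Hurwitz's theorem and (B) conclude.

For general $S$, the matrix $W=G_0+G_1F(w)$ is, for each $w$, a standard Gaussian matrix times $(I+F^*F)^{1/2}$. So $\dE\|W^{-1}\|\le C\sqrt k$. The additional factor $\det(I+W^{-1}S)$ tends to one in probability, and the mean of its $\log^+$ tends to zero. By subharmonicity, tightness and the limits are unchanged.
\end{proof}

\subsection{Proof of Proposition \ref{pr:gauss}}
Put $t=K/n$, $s=\sqrt{t/n}$, $A(z)=\hY_t(z)$ and $Z=A+sG$. We condition on $\cF_t$, and \eqref{eq:apriori} holds for $A$. Let the columns of $U$ and $V_0$ be left and right singular vectors for the $k$ smallest singular values of $A(z_0)$. These values are $O(k/n)$ by \eqref{eq:gap}. A subscript $\perp$ means that the rows in the directions $U$ are deleted.

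\emph{Step 1: the matrix $Z_\perp$.} For $\eta\ge t/C$, \eqref{eq:apriori} gives $\|N\|\le B\sqrt n\,K^{-1/4}$. Let $u$ be a unit vector in the span of $U$. By \eqref{eq:P}, for $|w|\le k$,
\begin{equation}\label{eq:theta}
\big(u^*(I-\eta\cH)u\big)^{1/2}=|P(z)(u,0)|\le Ck/K+BkK^{-1/4}\le k^{-20}.
\end{equation}
Thus $|U^*Av|^2\le k^{-40}(|Av|^2+\eta^2|v|^2)$ for all $v$. Hence $\cG\le\cG_\perp\le2\cG$, while $\cH_\perp\le\cH$ by the variational formula. So $A_\perp$ inherits the bounds \eqref{eq:apriori} for $\eta\ge t/C$.

Apply Proposition \ref{pr:flow} to $A_\perp$ with the Brownian noise and $t_+=t$. At $\eta_1=2kn^{\veps-1}$, w.o.p.\ for $|w|\le k$, the matrix $Z_\perp(z)$ satisfies
\begin{equation}\label{eq:perp}
\|N_\perp\|\le B\sqrt n\,k^{-1/4},\qquad\|N_\perp\|_2\le B\sqrt n,\qquad\|U^*A(z)\cG_\perp^{1/2}\|_2^2\le Ctk^{-39}.
\end{equation}
The last bound is part 1 of that proposition for the vectors $A(z)^*u$, combined with \eqref{eq:theta} and $A\cG A^*=\eta(I-\eta\cH)$.

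\emph{Step 2: its least singular value.} Splitting the columns along $V_0$ gives $Z_\perp(z_0)=(s\Gamma\ \ Z')$. Here $\Gamma$ is Gaussian with $k$ columns, and is independent of the square matrix $Z'$. The latter is a Gaussian perturbation of $A(z_0)$ deprived of $k$ singular triplets. So Proposition \ref{pr:flow} gives $\av g\le C$ for $Z'$ at $\eta=c_0k/n$, where $c_0$ is a small constant.

Write $u=u_1+u_2$, where $u_1$ lies in the span of the left singular vectors of $Z'$ with singular values at most $\eta$. This span has dimension at most $k/4$, so w.o.p.\ $|\Gamma^*u_1|\ge\frac14\sqrt k|u_1|$. The other singular values form a matrix $\Sigma_2$ with $\|\Sigma_2^{-1}\|_2\le C\sqrt k/\eta$. W.o.p.\ $\|\Gamma^*\Sigma_2^{-1}\|\le C\sqrt k/\eta$, whence
\[
|u_2|\le|Z'^*u|/\eta,\qquad|\Gamma^*u_2|\le C\sqrt k\,|Z'^*u|/\eta .
\]
Since $s\sqrt k\ge\eta$, we get $|u|\le C|Z_\perp(z_0)^*u|/\eta$. Thus $s_{\min}(Z_\perp(z_0))\ge ck/n$, that is $I-\eta_1\cH_\perp\ge cn^{-2\veps}$. By \eqref{eq:P} and \eqref{eq:perp}, this persists for $|w|\le k^{1/5}$.

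\emph{Step 3: its kernel.} Let $Q(w)$ be the projection on the $k$-dimensional kernel of $Z_\perp(z)$, and let $T$ be the pseudo-inverse of $Z_\perp(z)$. We have
\[
\partial_zQ=T\hat D_\perp Q,\qquad Q\le\eta_1\cG_\perp,\qquad T^*T\le B\cH_\perp/\eta_1 .
\]
By \eqref{eq:perp}, $\|\partial_wQ\|\le Bk^{-1/4}$ and $\|\partial_wQ\|_2\le B$ for $|w|\le k^{1/5}$. Let $V$ be an orthonormal frame of the kernel at $w=0$. On this disc the kernel is then spanned by $V+F(w)$, with $F$ holomorphic, $V^*F=0$ and $F(0)=0$. Cauchy's estimates give, on half of the disc,
\begin{equation}\label{eq:F}
\|F(w)\|\le B|w|k^{-1/4},\qquad\|F(w)\|_2\le B|w|,\qquad\|F(w)-wF_1\|_2\le B|w|^2k^{-1/5},
\end{equation}
where $F_1=F'(0)$. Up to a holomorphic factor without zeros, $\det Z(z)$ equals
\[
\det\big(s^{-1}U^*Z(z)(V+F(w))\big)=\det\big(G_0+G_1F(w)+S(w)\big).
\]
Here $(G_0,G_1)$ is $U^*G$ split along $V$ and its complement, and it is independent of $Z_\perp$. By \eqref{eq:perp}, the matrix $S=s^{-1}U^*A(V+F)$ satisfies $\|S\|^2\le Cn\eta_1k^{-39}\le k^{-36}$.

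\emph{Step 4: the intensity.} For each $w$,
\[
\log|\det(G_0+G_1F+S)|^2=\log\det(I+F^*F)+\mathrm{const}+O(\log k),
\]
with an error bounded in $L^1$. Indeed the squared modulus of a Gaussian determinant is a product of independent Gamma variables, whose logarithm has variance $O(\log k)$. The term $S$ is negligible, as at the end of the proof of Lemma \ref{le:sph}: the logarithm of its factor has a nonnegative mean by subharmonicity, and a positive part that tends to zero.

By \eqref{eq:F}, $\log\det(I+F^*F)=|w|^2\|F_1\|_2^2+o(1)$ for $|w|\le Ck^{1/20}$. So Green's formula gives, for the zeros $w_a$,
\[
\sum_a\varphi(w_a/k^{1/20})=\pi^{-1}\|F_1\|_2^2\,k^{1/10}\int\varphi+O(\log k).
\]
Comparing with \eqref{eq:girko} and Proposition \ref{pr:dens}, we find $\|F_1\|_2^2\to\pi f_\al(z_0)$ in probability. Lemma \ref{le:sph}, applied conditionally on $Z_\perp$, proves the first assertion.

Finally, at $w=0$, block inversion gives
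\[
\|Z^{-1}\|\le\|T\|+s^{-1}\|(G_0+S)^{-1}\|\,(1+\|U^*ZT\|).
\]
We have $\|T\|\le Cn/k$ and $\|T\|_2\le Bn/\sqrt k$. Hence w.o.p.\ $\|U^*ZT\|\le C+s\|G_1T\|\le Csn$. As $\dP(\|G_0^{-1}\|>k)\le1/k$, the second assertion follows. \qed

\subsection{Decorrelation from the conjugate point}
To pass from a real noise to a complex one, we need the singular vectors at $z$ and at $\bar z$ to be almost orthogonal.

\begin{lemma}[Decorrelation]\label{le:dec}
There is $c_1>0$, independent of $\vartheta$ and $\veps$, with the following property. Let $t\le K/n$, and let $R,R'$ be associated with $Z_t$ at two points $(w,\eta)$, $(w',\eta')$ as in Proposition \ref{pr:comp}. Then w.o.p.\ $|\tr(R'^\top R)|\le k^Cn^{2-c_1}$.
\end{lemma}

\begin{proof}
Follow from time $t_1$ two characteristics, at $z$ and $z'$, which both end at $\eta_2=n^{c_2/4-1}$. The constant $c_2$ is chosen below. Along them $\eta\asymp\eta'\asymp t+\eta_2$, where $t$ now denotes the running time. Set $\Theta=\tr(\cG\overline{\cG'})$.

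The proof of \eqref{eq:bil} applies to $\Theta$, with $N_1=N_2=\overline{\cG'}^{1/2}\cG^{1/2}$ and with $\overline{\cG'}$ in the role of $\cH$. The only change is in the two main cross terms, which now pair $p$ with $\bar p'$ and $q$ with $\bar q'$. They vanish for the Brownian noise. For the real noise their drift is
\[
2\operatorname{Re}\sum_i\overline{\phi_i^\top R'^\top R\phi_i}\,\tr(C_i\overline{\cG'}\cG).
\]
Thus by (N2), up to $O_*(\Theta)$, the drift of $\Theta$ per unit of $t$ is at most
\begin{equation}\label{eq:Theta}
\frac2n|\tr(R'^\top R)|\,\Theta+\frac{\La\delta n}{\eta^2}.
\end{equation}

We claim that during the real stage, once $\eta\le t_1/\log n$,
\begin{equation}\label{eq:angle}
|\tr(R'^\top R)|\le(1-c)\|R\|_2\|R'\|_2 .
\end{equation}
At such times $\xi=o(1)$, so $\|R\|_2^2\asymp n/\eta$ by \eqref{eq:chi}. Also $\av{g^2}\le C$, by Propositions \ref{pr:init} and \ref{pr:flow}. Let $\varsigma_j$ be the column sums of $M_t$, so that $\av{\varsigma^2}\le C$, and let $J=\{i:\sum_j(M_t)_{ij}\varsigma_j\le C_2\}$. Then $|J^c|\le Cn/C_2$. The $j$-th row of $R$ has squared norm at most $g_j/\eta$, so $\|1_JR\|_2\ge\frac12\|R\|_2$ for a large constant $C_2$. Schur's test gives $\|1_J\Pi M_t\|\le C$.

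Next, $\Pi(M_t-z)R=\Pi D^{-1}\hY_tR$ has Hilbert--Schmidt norm $O(\sqrt n)$. Since $M_t$ is real, the same holds for $\Pi(M_t-\bar z')\overline{R'}$. For bounded $\zeta\in\dC$ we get
\[
1_J\Pi(M_t-\bar z')(R-\zeta\overline{R'})=(z-\bar z')1_JR+O(\sqrt n).
\]
As $|z-\bar z'|\ge c$, it follows that $\|R-\zeta\overline{R'}\|_2\ge c\|R\|_2$. Optimizing in $\zeta$ proves \eqref{eq:angle}.

By \eqref{eq:chi} and \eqref{eq:angle}, the first term in \eqref{eq:Theta} contributes at most $(1-c)\Theta(d\tau+d\tau')/2$. Choose $c_2<\min(c,\gamma)/2$, and consider $\Theta+n(\eta\eta')^{(c_2-1)/2}$. The second term in \eqref{eq:Theta} has a negligible effect on its logarithm, because $\delta\le C\eta^\gamma$ for $t>t_*$, and $t_*\eta_2^{-1-c_2}=o(1)$. This logarithm thus grows at rate at most $1-c_2$. The initial period $\eta\ge t_1/\log n$ costs a factor $\La$. The Brownian period has bounded $\tau$-length, since $K\le n\eta_2$. Initially $\Theta\le Cn/t_1$. At the end we therefore have
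\[
\eta_2^2\Theta\le\La\,n\eta_2(\eta_2/t_1)^{c_2}\le n^{-c_2/4}.
\]

Return to the matrices $R,R'$ of the statement, which satisfy $\|R\|_2,\|R'\|_2\le k^Cn$. Let $Q,Q'$ project on the right singular vectors with singular values at most $\eta_2$. Then $\|(I-Q)R\|_2^2\le Cn/\eta_2=Cn^{2-c_2/4}$, and likewise for $R'$. Also $\|\overline{Q'}Q\|^2\le4\eta_2^2\Theta$. Splitting $R$ and $R'$ accordingly gives the lemma with $c_1=c_2/8$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:comp}}
By Dynkin's formula, the difference to be bounded is the integral over $t\le K/n$ of the expected difference between the jump generator and the Brownian generator, applied to $f\circ\mathcal J$ at $Z_t$.

On the support of $\sigma$, \eqref{eq:apriori} and monotonicity in $\eta$ give $g,h\le k^C$ w.o.p. We also have $|r|\le k^C$, by integrating $|\partial_\eta r|\le\sqrt{gh}/\eta$ up to $\eta=1$. Outside this event the generators are polynomially bounded. A jump changes $\log\det(Z^*Z+\eta^2)$ by
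\[
\log\Delta=2\operatorname{Re}(ar)-\operatorname{Re}(a^2r^2)+|a|^2gh+O(|a|^3k^C).
\]
In the Taylor expansion of $f$, the first order term is centered. The third order terms contribute at most $k^Cn\max|a|\le k^Cn^{1/2}$ per unit of time. The second order terms involve three kinds of integrals, taken at two points of the support of $\sigma$:
\[
\int|a|^2gh\,d\nu,\qquad\int|a|^2r\bar r'\,d\nu,\qquad\int a^2rr'\,d\nu .
\]
By (N2), the first two agree with their Brownian counterparts up to $k^Cn\delta$. The third vanishes for the Brownian noise. For the real noise it equals $\frac1n\tr(R'^\top R)+O(k^Cn\delta)$, to which Lemma \ref{le:dec} applies. After integration in time, the total error is at most
\[
k^C\big(n^{-1/2}+(K/n)^\gamma+nt_*+n^{-c_1}\big).
\]
This is less than $1/k$ when $\vartheta$ is small. \qed

\end{document}
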